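\documentclass[12pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{question}{Question}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\HF}{{\sf HF}}
\newcommand{\hh}{\tilde h}

\title{On the phases of the square-lattice dimer model\\ with aligning interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the interacting dimer model on the square lattice, a dimer covering receives a factor $w\ge1$ for each face bordered by two dimers. The model is critical at $w=1$ and forms a columnar crystal when $w$ is large. Simulations indicate that the crystal melts without passing through a plaquette phase.

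We prove this by classifying the periodic Gibbs states of zero tilt for every $w\ge1$. Either there is at most one such state, and its height function is delocalized, or there are exactly four extremal ones, with the same symmetries as the four columnar coverings. In particular, plaquette, mixed and nematic order occur at no temperature.

The proof compares the height function with its flipped translate across circuits of small blocks, and extends cluster swapping to the plaquette interaction.
\end{abstract}

\section{Introduction}

A dimer covering of the square lattice is a set of edges that meets every vertex exactly once. The uniform model was solved by Kasteleyn~\cite{Kas61} and by Temperley and Fisher~\cite{TF61}, and its ergodic Gibbs states are known~\cite{She05,KOS06}. We study the model in which a covering receives a factor $w=e^{1/T}\ge1$ for every \emph{flippable} face, that is, a face bordered by two parallel dimers. It goes back to Heilmann and Praestgaard~\cite{HP77}. Its energy is the potential term of the Rokhsar--Kivelson quantum dimer model~\cite{RK88}, and it is not believed to be integrable.

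The energy is minimized by the four \emph{columnar} coverings, in which the dimers are stacked like the rungs of parallel ladders. Several kinds of order have been proposed for dimers on this lattice:
\begin{itemize}
\item \emph{Columnar} order keeps the unit translation in one coordinate direction and breaks it in the other.
\item \emph{Plaquette} order selects a quarter of the faces, each of which tends to carry two dimers of random orientation. It breaks both unit translations and keeps a quarter-turn. A \emph{mixed} phase breaks both translations and all quarter-turns.
\item \emph{Nematic} order breaks the quarter-turns and keeps all translations.
\end{itemize}
Plaquette and mixed order have been reported for the quantum model~\cite{Syl06,RPM08}, and nematic order for a different classical interaction~\cite{PCF14}. For the present model, Alet, Ikhlef, Jacobsen, Misguich and Pasquier~\cite[Section~V]{AIJ06} raised the possibility that the columnar crystal melts through a plaquette phase. Their simulations, like those in~\cite{AJM05}, found no such phase and a single Kosterlitz--Thouless transition at $T\approx0.65$.

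To our knowledge, the rigorous results that identify the phase concern the two ends of the temperature range. Crystalline order at large $w$ was shown in~\cite{HP77}. For $w$ close to $1$, Giuliani, Mastropietro and Toninelli~\cite{GMT17} constructed a Gibbs state with Gaussian height fluctuations of logarithmic variance; see~\cite{GMRT26} for a recent study of weakly interacting dimers near freezing. Without a small parameter, Lammers and Tassy~\cite{LT24} proved strict convexity of the surface tension for monotone Lipschitz surfaces, a class that includes perturbed dimer models. This determines the macroscopic shape but not the number or symmetry of the phases.

We obtain the following for all $w\ge1$.
\begin{itemize}
\item Gibbs states of the dimer model: the periodic states of zero tilt either number at most one, or are the mixtures of four columnar states.
\item Height function: the second case holds exactly when the height function has a periodic Gibbs state. The extremal periodic states then form an increasing sequence indexed by $\Z$.
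\end{itemize}

Two earlier ideas enter the proof. The first is the comparison of a height function with its flipped translate, which Glazman and Peled~\cite{GP23} used for the six-vertex model. The second is Sheffield's swapping of infinite clusters~\cite[Chapter~8]{She05}. Sheffield treats nearest-neighbour potentials, for which the state of a given tilt is unique in the plane. Uniqueness fails here, because the interaction couples faces at distance two and clusters can cross. We therefore give a self-contained version of the swapping argument, which does not use planar duality.

\section{Results}

We index the faces of the square lattice by $\Z^2$ and call them \emph{sites}. Put $\Lambda_n=[-n,n]^2\cap\Z^2$. The \emph{class} $\kappa(x)\in\Z/4\Z$ of a site equals $0,1,2,3$ when $x\equiv(0,0),(1,0),(1,1),(0,1)\pmod 2$, respectively. A \emph{height function} is a map $h\colon\Z^2\to\Z$ with $h\equiv\kappa\pmod4$ and $|h(x)-h(y)|\le3$ for adjacent $x,y$. Placing a dimer between adjacent faces whose heights differ by $3$ gives the standard bijection between dimer coverings and height functions modulo constants in $4\Z$.

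For $k\in\Z$, let $c_k$ be the unique height function with values in $\{k,k+1,k+2,k+3\}$. The functions $c_0,\dots,c_3$ give the four columnar coverings. Every lattice automorphism $g$ acts on height functions by $h\mapsto\pm h\circ g+t$, where the sign and the residue of $t$ modulo $4$ are determined by $g$. We call these maps \emph{symmetries}. They permute the functions $c_k$, and they do so transitively: the quarter-turn $g(x_1,x_2)=(1-x_2,x_1)$ gives $c_k\circ g-1=c_{k-1}$.

For a finite $\Lambda\subset\Z^2$ and a height function $\eta$, the measure $\HF_\Lambda^\eta$ is supported on height functions equal to $\eta$ off $\Lambda$ and is given by
\[
\HF_\Lambda^\eta(h)=\frac{w^{N_\Lambda(h)}}{Z_\Lambda(\eta)},
\]
where $N_\Lambda(h)$ counts the flippable sites that have a neighbour in $\Lambda$. Gibbs states for the height function and for the dimer model are defined by the corresponding DLR equations. A state is \emph{extremal} if it is tail trivial, and \emph{periodic} if it is invariant under $(m\Z)^2$ for some even $m$.

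\subsection{Gibbs states of the dimer model}

A dimer state has \emph{zero tilt} if $h(x)-h(0)=o(|x|)$ almost surely. It is \emph{localized} if the variables $h(x)-h(0)$, $x\in\Z^2$, form a tight family. Let $\cG_w$ be the set of periodic Gibbs states of zero tilt.

\begin{theorem}[Gibbs states: dimers]\label{thm:dimers}
For every $w\ge1$, exactly one of the following holds.
\begin{enumerate}
\item[(i)] The set $\cG_w$ has at most one element. This element is extremal, is invariant under all lattice automorphisms, and is not localized.
\item[(ii)] The set $\cG_w$ is the convex hull of four distinct extremal localized states $\mu_0,\dots,\mu_3$. A lattice automorphism maps $\mu_k$ to $\mu_l$ if and only if it maps the covering of $c_k$ to the covering of $c_l$.
\end{enumerate}
\end{theorem}

Thus every extremal state in $\cG_w$ is either fully symmetric or columnar. The theorem also applies to crystals defined, as in~\cite{AIJ06}, by a finite correlation length.

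\begin{corollary}\label{cor:decay}
Suppose that, in some $\mu\in\cG_w$, the occupation variables of any two edges at distance $r\ge1$ have covariance $O(r^{-2-\varepsilon})$ for some $\varepsilon>0$. Then (ii) holds and $\mu$ is a mixture of $\mu_0,\dots,\mu_3$.
\end{corollary}

\begin{remark}
The set $\cG_w$ is non-empty by the existence theory in~\cite{LT24}; we do not use this. For $w$ close to $1$, the state of~\cite{GMT17} is not localized, so (i) holds and that state is the only element of $\cG_w$. For large $w$, (ii) holds. We do not prove that the passage from (i) to (ii) happens at a single value of $w$.
\end{remark}

\subsection{Gibbs states of the height function}

We write $\preceq$ for stochastic domination.

\begin{theorem}[Gibbs states: height function]\label{thm:heights}
In case (i), the height function has no periodic Gibbs state. In case (ii), its periodic Gibbs states are the mixtures of distinct extremal states
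\[
\cdots\preceq\nu_{-1}\preceq\nu_0\preceq\nu_1\preceq\cdots.
\]
A symmetry maps $\nu_k$ to $\nu_l$ if and only if it maps $c_k$ to $c_l$. The dimer marginal of $\nu_k$ is $\mu_{k\bmod4}$.
\end{theorem}

\begin{remark}
Monotonicity alone does not exclude plaquette order. If the factor $w$ is given only to the faces of classes $0$ and $2$, then summing over their heights gives the six-vertex model with $a=b=1$ and $c^2=2w$. That model is monotone, and its ordered phase at $w>2$ is a plaquette phase of the dimers. Our proof uses that the interaction is invariant under unit translations.
\end{remark}

\subsection{Overview of the proofs}

\paragraph{Symmetry of localized states.}
Let $\nu$ be an extremal periodic state of the height function. A height of at least $j$ at a site of class $j$ forces the heights on a $2\times3$ block to lie above those of a flipped translate $\Theta_jh$. Circuits of such blocks are thick enough to screen the interaction. Hence, if the smaller heights do not percolate on this class, then $\nu\succeq\Theta_j\nu$. Planar non-coexistence gives such an inequality, or a reversed one, at every level. Together they force $\nu=\Theta_j\nu$ for some $j$. On dimers, $\Theta_j$ is a unit translation.

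\paragraph{Comparison of two states.}
For two independent height functions, we join their disagreement sites into clusters whose signs can be reversed without changing the weight. Reversing the infinite negative clusters in a box of side $n$ costs relative entropy $O(n)$. Only $o(n)$ relative heights of the two functions are relevant, so the total cost is $o(n^2)$ and the result is again a Gibbs measure. The Burton--Keane argument then shows that infinite clusters of both signs cannot coexist. It follows that distinct extremal states are localized and ordered.

\section{FKG and clusters for pairs of height functions}\label{sec:pairs}

From now on $w\ge1$ is fixed. We use the following consequences of the definitions.
\begin{itemize}
\item Height functions are closed under pointwise maximum and minimum.
\item The increment between adjacent sites takes one of two values that differ by $4$. The increment between diagonally adjacent sites is $\pm2$.
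\item A site $x$ is flippable if and only if its two neighbours of class $\kappa(x)+1$ have a common height $a$ and its other two neighbours have height $a+2$.
\end{itemize}
In particular, the restriction of $\HF_\Lambda^\eta$ to $\Lambda$ depends only on the values of $\eta$ within $\ell^1$-distance $2$ of $\Lambda$.

The function $2x_1-\mathbf1[x_1+x_2\text{ odd}]$ is a height function. Taking the maximum and the minimum of its images under four rotations, we obtain height functions
\[
V^\pm(x)=\pm2|x|_\infty+O(1).
\]
If $h(x)=o(|x|)$ and $t\in4\Z$, then $h\vee(V^-+t)$ and $h\wedge(V^+-t)$ differ from $h$ at finitely many sites. For large $t$ they are as high, or as low, as we wish on a given box. We call these changes \emph{raising} and \emph{lowering} $h$.

\subsection{Clusters and their signs}

Given height functions $h,\hh$, let $D=h-\hh$. A site is \emph{positive} or \emph{negative} according to the sign of $D$. Two sites are \emph{$*$-adjacent} if their $\ell^\infty$-distance is $1$. A site is a \emph{gate} if $D\ne0$ at two opposite neighbours and $D=0$ at the other two. The gate is \emph{aligned} if the two non-zero values have the same sign. Let $n_x\in\{0,1,2\}$ be the number of the functions $h,\hh$ for which $x$ is flippable.

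\begin{lemma}\label{lem:gate}
A positive site is never $*$-adjacent to a negative one. At a gate, $n_x=1$ if the gate is aligned and $n_x=0$ otherwise. At all other sites, $n_x$ is determined by $h\vee\hh$ and $h\wedge\hh$.
\end{lemma}

\begin{proof}
The function $D$ takes values in $4\Z$ and changes by at most $4$ between $*$-adjacent sites. This gives the first claim. If $x$ is not a gate, then its neighbours with $D\ne0$ are $*$-connected and share a sign. On the four neighbours of $x$, the pair $h,\hh$ therefore coincides with $h\vee\hh,h\wedge\hh$ up to order.

Let $x$ be a gate, with $D\ne0$ at $y,y'$. Diagonal increments are $\pm2$. Hence the other two neighbours have a common height $a$, and at each of $y,y'$ the two functions take the values $a-2$ and $a+2$. If the gate is aligned, one function equals $a-2$ at both $y$ and $y'$ and the other equals $a+2$ at both, so exactly one is flippable at $x$. Otherwise neither is.
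\end{proof}

Every gate is aligned for the pair $h\vee\hh,h\wedge\hh$. Hence
\[
N_\Lambda(h\vee\hh)+N_\Lambda(h\wedge\hh)\ge N_\Lambda(h)+N_\Lambda(\hh).
\]
This is the FKG lattice condition (compare~\cite{LT24}). By~\cite{FKG71,Hol74}, the measure $\HF_\Lambda^\eta$ is positively associated and increasing in $\eta$. An extremal Gibbs state is a limit of such measures, so it is positively associated too.

Next we add bonds in the manner of Fortuin and Kasteleyn. Let $(\beta_x)_{x\in\Z^2}$ be independent Bernoulli variables with parameter $1-1/w$. Declare an aligned gate \emph{open} if $\beta_x=1$, and all other gates closed. A \emph{configuration} $Y$ consists of $h$, $\hh$ and the set of open gates. If $h,\hh$ are independent samples of Gibbs states, then $Y$ obeys the DLR equations for the following local weights: $w-1$ at an open gate, $1$ at a closed gate, and $w^{n_x}$ at any other site.

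Join two sites of $\{D\ne0\}$ if they are $*$-adjacent, or if they lie on opposite sides of an open gate. The resulting \emph{clusters} have constant sign. To \emph{reverse} a cluster is to exchange $h$ and $\hh$ on it. By Lemma~\ref{lem:gate}, this gives a configuration with the same clusters and the same local weights. In particular, reversing the finite clusters that meet a given finite set preserves any measure obeying the DLR equations.

Raising $h$ does not break positive clusters, provided we keep open the positive gates that remain gates. Indeed, if such a site ceases to be a gate, a third neighbour has become positive, and it is $*$-adjacent to the first two.

\subsection{The Burton--Keane argument}

We need a form of~\cite{BK89} for models with hard constraints; see also~\cite{CPST21}. Consider a planar lattice with edges of bounded length, and a subgraph that is a local function of a configuration. Assume that the configuration is governed by a $\sigma$-finite measure obeying the DLR equations. A \emph{fork} is a finite connected set whose removal splits its cluster into at least three infinite parts.

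\begin{lemma}\label{lem:BK}
Suppose that, for every $r$, almost every configuration admits a finite change of positive weight that puts all infinite clusters meeting $\Lambda_r$ into one cluster.
\begin{enumerate}
\item[(a)] If there are exactly two infinite clusters with positive measure, then there is exactly one with positive measure.
\item[(b)] If there are at least three with positive measure, then there is a fork with positive measure.
\item[(c)] In any configuration, $\Lambda_n$ contains at most $Cn$ disjoint forks.
\end{enumerate}
\end{lemma}

\begin{proof}
By the DLR equations, finite changes take a set of positive measure to a set of positive measure. They cannot turn finite clusters into an infinite one. This gives (a). For (b), merge three infinite clusters by a change that leaves the graph unaltered outside some $\Lambda_R$. Any finite connected subset of the new cluster that contains all its vertices in $\Lambda_R$ is a fork. For (c), contract each fork to a vertex and apply the usual bound on the number of trifurcation points.
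\end{proof}

\section{The symmetry of localized states}\label{sec:symmetry}

For $j\in\Z$, let $\bL_j$ be the set of sites of class $j$. This is a coset of $(2\Z)^2$, which we view as a square lattice of mesh $2$. Let $e_j=(1,0)$ for even $j$ and $e_j=(0,1)$ for odd $j$, and define
\[
\Theta_jh(x)=2j-3-h(x+e_j).
\]
This map is a symmetry. It reverses the order and fixes $c_{j-3}$. The goal of this section is the following statement.

\begin{proposition}\label{prop:symmetry}
Let $\nu$ be an extremal periodic Gibbs state of the height function. There is a unique $j\in\Z$ such that $\Theta_j\nu=\nu$.
\end{proposition}

The first step adapts the comparison in~\cite[Section~6]{GP23} to an interaction of range two.

\begin{lemma}\label{lem:compare}
Let $\nu$ be a Gibbs state of the height function.
\begin{enumerate}
\item[(a)] If $\{h<j\}$ almost surely has no infinite cluster in $\bL_j$, then $\nu\succeq\Theta_j\nu$.
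\item[(b)] If $\{h>j\}$ almost surely has no infinite cluster in $\bL_j$, then $\nu\preceq\Theta_{j+3}\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $c=c_{j-3}$ and $e=e_j$, and let $e^\perp$ be the other coordinate vector. For $v\in\bL_j$, define the block
\[
B(v)=\{v-e,v\}+\{-e^\perp,0,e^\perp\}.
\]
Suppose $h(v)\ge j$. The possible increments give $h\ge j-3$ at $v\pm e$, $h\ge j-1$ at $v\pm e^\perp$, and $h\ge j-2$ at the four diagonal neighbours. In other words, $h\ge c$ on $v+\Lambda_1$. Since $\Theta_jc=c$, it follows that $\Theta_jh\le c$ on $v-e+\Lambda_1$. Therefore
\begin{equation}\label{eq:block}
h(v)\ge j\quad\Longrightarrow\quad h\ge c\ge\Theta_jh\ \text{ on }B(v).
\end{equation}

The blocks cover $\Z^2$, and two distinct blocks that overlap have adjacent centres. Moreover,
\begin{equation}\label{eq:cover}
|x-y|_1\le2\quad\Longrightarrow\quad x\in B(u),\ y\in B(v)\ \text{ for some equal or adjacent }u,v\in\bL_j.
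\end{equation}
To see this, take $e=(1,0)$, so that the blocks group the columns into pairs. If $x,y$ lie in the same pair of columns, their rows differ by at most $2$, and vertically adjacent blocks suffice. Otherwise they lie in adjacent pairs and their rows differ by at most $1$. Two consecutive rows are always covered by a common row of blocks.

Let $O$ consist of $\bL_j\setminus\Lambda_n$ together with the sites joined to it by a path in $\bL_j$ whose sites in $\Lambda_n$ all have $h<j$. Let $\partial O$ be the set of sites of $\bL_j\setminus O$ adjacent to $O$. Then $h\ge j$ on $\partial O$. Let $\cD$ be the finite set of sites that lie in no block $B(v)$ with $v\in O\cup\partial O$.

We claim that every $y\notin\cD$ within $\ell^1$-distance $2$ of some $x\in\cD$ lies in a block centred in $\partial O$. If not, some block containing $y$ is centred in $O$. As overlapping blocks have adjacent centres, all blocks containing $y$ are then centred in $O$. By~\eqref{eq:cover}, $x$ lies in a block centred in $O\cup\partial O$, which is a contradiction. By~\eqref{eq:block}, we thus have $h\ge c\ge\Theta_jh$ at every site outside $\cD$ that interacts with $\cD$.

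The event that $O$ equals a given set depends only on the values $h(v)$ for $v\in O\cup\partial O$. For such $v$, both $v$ and $v-e$ lie outside $\cD$. The event is therefore determined by $h$ off $\cD$, and also by $\Theta_jh$ off $\cD$. Both $\nu$ and $\Theta_j\nu$ are Gibbs states. Hence, for a bounded increasing function $f$ depending on a finite set $A$,
\[
\E[f(h);A\subset\cD]\ \ge\ \E[\HF_{\cD}^{c}(f);A\subset\cD]\ \ge\ \E[f(\Theta_jh);A\subset\cD].
\]
The clusters of $\{h<j\}$ are finite, so $\nu(A\subset\cD)\to1$ as $n\to\infty$. This proves (a).

(b) Put $\Theta=\Theta_{j+3}$. The set $\{\Theta h<j+3\}\cap\bL_{j+3}$ is a translate of $\{h>j\}\cap\bL_j$. Applying (a) to $\Theta\nu$ gives $\Theta\nu\succeq\Theta^2\nu$. Now apply the order-reversing map $\Theta^{-1}$.
\end{proof}

The second step uses the non-coexistence theorem of Sheffield~\cite{She05}, in the form given by Duminil-Copin, Raoufi and Tassion~\cite[Theorem~1.5]{DRT19}: \emph{no positively associated bond percolation on a biperiodic planar graph, invariant under the period lattice, has almost surely both a unique infinite cluster and a unique infinite dual cluster.}

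\begin{lemma}\label{lem:noncoex}
Let $\nu$ be extremal and periodic, and let $j\in\Z$. At least one of the sets $\{h\le j\}$ and $\{h\ge j+4\}$ almost surely has no infinite cluster in $\bL_j$.
\end{lemma}

\begin{proof}
Otherwise, by tail triviality, both have one almost surely. Open an edge of $\bL_j$ when $h\ge j+4$ at both ends. This percolation is positively associated and ergodic, and it has an infinite cluster and an infinite dual cluster.

Since $h$ is stationary and has bounded increments, the ergodic theorem gives $h(x)=o(|x|)$. Raising $h$ merges clusters and lowering $h$ merges dual clusters, so Lemma~\ref{lem:BK} applies to both. The number of infinite clusters is constant, so by (a) it is not two. If it were at least three, then (b) and periodicity would give order $n^2$ disjoint forks in $\Lambda_n$ on average, contradicting (c). The same holds for the dual. Both infinite clusters are thus unique, which the theorem above forbids.
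\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:symmetry}]
Lemmas~\ref{lem:compare} and~\ref{lem:noncoex} show that for every $i\in\Z$,
\begin{equation}\label{eq:alt}
\nu\succeq\Theta_{i+1}\nu\qquad\text{or}\qquad\nu\preceq\Theta_i\nu .
\end{equation}
Let $X$ have the law of $h(x)$, where $x$ is uniform in a period cell. Under $\Theta_i\nu$, this law becomes that of $2i-3-X$. So $\nu\succeq\Theta_i\nu$ fails for large $i$, and $\nu\preceq\Theta_i\nu$ fails for very negative $i$. By~\eqref{eq:alt}, there is a largest $j$ with $\nu\succeq\Theta_j\nu$. Taking $i=j$ in~\eqref{eq:alt} gives $\nu\preceq\Theta_j\nu$, so the two measures are equal. Then $X$ is symmetric about $j-\frac32$, and this determines $j$.
\end{proof}

We call $k=j-3$ the \emph{index} of $\nu$. The law of $X$ is symmetric about $k+\frac32$, as it is for $c_k$. A symmetry $h\mapsto\pm h\circ g+t$ sends $X$ to $\pm X+t$. It therefore acts on indices exactly as it acts on the functions $c_k$.

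\section{Comparison of two Gibbs states}\label{sec:swap}

In this section we show that infinite clusters of opposite signs do not coexist, and deduce that distinct states are ordered and localized.

\subsection{A bound on the free energy}

\begin{lemma}\label{lem:free}
There is a constant $F$ such that the following holds, with $C$ depending only on $w$. For every height function $\eta$ and every $n\ge1$,
\[
\log Z_{\Lambda_n}(\eta)\le(2n+2)^2F+Cn.
\]
If $\mu\in\cG_w$ has period $m$ and $m$ divides $2n+2$, then
\[
\E_\mu\log Z_{\Lambda_n}(h)\ge(2n+2)^2F-Cn.
\]
\end{lemma}

\begin{proof}
For a lattice square $S$ of side $\ell$, let $z_S(\eta)$ be the sum of $w^{\#\text{flippable interior sites}}$ over the height functions on $S$ that equal $\eta$ on its perimeter. Put
\[
F=\sup_{S,\eta}\ell^{-2}\log z_S(\eta)<\infty.
\]
For $S=\Lambda_{n+1}$ we have $\log Z_{\Lambda_n}=\log z_S+O(n)$. This gives the first bound.

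Now let $S=\Lambda_{n+1}$ and $\ell=2n+2$, and write $a(S)=\E_\mu\log z_S(h)$. For odd $k$, the square $kS$ is tiled by $k^2$ translates of $S$ by vectors in $(m\Z)^2$. By the DLR equations, $a(kS)$ equals, up to $O(k\ell)$, the conditional entropy of the interior of $kS$ given its exterior plus $\log w$ times the mean number of flippable sites in $kS$. The increments along the perimeters of the tiles have entropy $O(k^2\ell)$. Given its perimeter, each tile contributes at most $a(S)$, by Jensen's inequality. Hence
\begin{equation}\label{eq:subadd}
a(kS)\le k^2\big(a(S)+C\ell\big).
\end{equation}

It remains to show that $\liminf_k(k\ell)^{-2}a(kS)\ge F$. Fix a square $S'$ of side $\ell'$ and a height function $\eta$. Reflection in a row or column of sites preserves classes. We may thus tile the plane by reflected copies of $S'$, with the reflected values of $\eta$ on their perimeters. Filling the tiles independently gives a uniformly bounded family of height functions $p$, in which each tile has total weight at least $z_{S'}(\eta)$.

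Write $kS=\Lambda_N$ and fix $\varepsilon>0$. With probability tending to one, $|h|\le\varepsilon N$ on $\Lambda_N$, where we normalize $h(0)=0$. Choose $t\in4\Z$ with $t=2(1-\varepsilon)N+O(1)$ and set
\[
p'=\Big[p\vee\big(h\wedge(V^+-t)\big)\Big]\wedge\Big[h\vee(V^-+t)\Big].
\]
For large $N$, this height function equals $h$ on the perimeter of $\Lambda_N$ and equals $p$ on $\Lambda_{(1-2\varepsilon)N}$. As $w\ge1$, we get
\[
\log z_{kS}(h)\ge(1-5\varepsilon)(2N/\ell')^2\log z_{S'}(\eta).
\]
Since $\log z_{kS}\ge0$ always, and $\varepsilon,S',\eta$ are arbitrary, the claim follows. Combined with~\eqref{eq:subadd}, it gives the second bound.
\end{proof}

\subsection{Swapping infinite clusters}

Let $\mu,\tilde\mu\in\cG_w$ have a common period $m$. Sample two independent coverings from them. Choose their height functions so that $D(0)$ is distributed according to counting measure on $4\Z$, and then open gates as in Section~\ref{sec:pairs}. We identify configurations that differ by a common shift of $h$ and $\hh$. This defines a $\sigma$-finite measure $\bP$.

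Using any other site in place of $0$ gives the same measure. Hence $\bP$ is invariant under $(m\Z)^2$ and obeys the DLR equations. Also, $\bP(|D(z)|\le M)\le M/2+1$ for every site $z$.

\begin{proposition}\label{prop:swap}
Let $\mathcal E$ be the event that there are both an infinite positive cluster and an infinite negative cluster. Then $\bP(\mathcal E)=0$.
\end{proposition}

\begin{proof}
The event $\mathcal E$ is translation invariant and is unaffected by finite changes. Let $Y'$ be obtained from $Y$ by reversing all infinite negative clusters. Let $\bP'$ be the image under this map of the restriction of $\bP$ to $\mathcal E$. Reversing clusters does not change $|D|$.

\medskip\noindent\emph{Step 1: $\bP'$ obeys the DLR equations.}
Fix a box $B$, a site $z\notin B$ and $M>0$, and put $I=\mathbf1[|D(z)|\le M]$. Let $\gamma_B$ be the kernel that resamples the heights in $B$ and the states of the gates with a neighbour in $B$. Take a local function $\varphi$ with $|\varphi|\le I$, and put $\psi=\varphi-\gamma_B\varphi$. We must show that $\bP'(\psi)=0$.

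Choose $R$ so that $\Lambda_{R-2}$ contains $B$, $z$ and all sites on which $\psi$ depends. Fix a multiple $L>2R$ of $m$, and let $G_n=(L\Z)^2\cap\Lambda_{n/2}$. Write $\psi_x$ and $I_x$ for the translates of $\psi$ and $I$. Below, $n$ is large and $m$ divides $2n+2$.

Let $Y^n$ be obtained from $Y$ by reversing all negative clusters that meet $\Z^2\setminus\Lambda_n$. Condition on the \emph{exterior} of $Y$, meaning the heights off $\Lambda_n$ and the gates with no neighbour in $\Lambda_n$. The map $Y\mapsto Y^n$ is then injective and preserves weights. Its values have the exterior heights $h\vee\hh$ and $h\wedge\hh$. Let $Q$ be the finite-volume Gibbs measure with this new exterior. The conditional law of $Y^n$ is $Q$ conditioned on a set of probability $e^{-\Delta}$, where
\[
\Delta=\log\frac{Z_{\Lambda_n}(h\vee\hh)\,Z_{\Lambda_n}(h\wedge\hh)}{Z_{\Lambda_n}(h)\,Z_{\Lambda_n}(\hh)}
\ \le\ \bar\Delta:=2(2n+2)^2F+2Cn-\log\big(Z_{\Lambda_n}(h)Z_{\Lambda_n}(\hh)\big).
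\]
The variable $\bar\Delta$ depends only on the two coverings. By Lemma~\ref{lem:free}, it is non-negative and has mean at most $4Cn$.

Under $Q$, condition on everything that is not resampled by the kernels $\gamma_{B+x}$, $x\in G_n$. The variables $I_x$ are then fixed. The variables $\psi_x$ are independent and centred, with $|\psi_x|\le2I_x$. Hoeffding's lemma gives, for every real $t$,
\[
Q\Big[\exp\sum_{x\in G_n}(t\psi_x-2t^2I_x)\Big]\le1.
\]
By Jensen's inequality,
\begin{equation}\label{eq:entropy}
\E\Big[\sum_{x\in G_n}(t\psi_x-2t^2I_x)(Y^n)\ \Big|\ \text{exterior of }Y\Big]\le\bar\Delta.
\end{equation}

Fix $\varepsilon>0$ and put $z_n=(n+1,0)$. Integrate~\eqref{eq:entropy} with respect to $\bP$ over the event $\mathcal E\cap\{|D(z_n)|\le\varepsilon n\}$, which is determined by the exterior. The right side gives at most $4Cn(\varepsilon n/2+1)$. In each term on the left we make two changes.
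\begin{itemize}
\item We drop the condition $|D(z_n)|\le\varepsilon n$. The term vanishes unless $|D(z+x)|\le M$, so the change matters only if $|D(z_n)-D(z+x)|>\varepsilon n-M$. By zero tilt, the error is $o(1)$.
\item We replace $Y^n$ by $Y'$. These agree on $\Lambda_R+x$ unless a finite cluster meets this box and leaves $\Lambda_n$. By periodicity and dominated convergence on the finite-measure set $\{I_x=1\}$, the error is $o(1)$.
\end{itemize}
Both errors are uniform in $x\in G_n$. We obtain
\[
|G_n|\big(t\,\bP'(\psi)-2t^2\,\bP'(I)\big)\le2C\varepsilon n^2+o(n^2).
\]
Let $n\to\infty$ and then $\varepsilon\to0$. This gives $t\,\bP'(\psi)\le2t^2\,\bP'(I)$ for all real $t$, so $\bP'(\psi)=0$.

\medskip\noindent\emph{Step 2: $\bP'=0$.}
Under $\bP'$, almost every configuration has at least two infinite clusters, all of them positive. Both height functions grow sublinearly, since they lie between the original $h\wedge\hh$ and $h\vee\hh$. Raising the first function merges the infinite clusters that meet a given box. So Lemma~\ref{lem:BK} applies.

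A single infinite cluster has measure zero, so by part (a) the same holds for exactly two. Suppose that $\bP'\ne0$. By part (b), there are $R$ and $M$ such that
\[
\bP'\big(\Lambda_R\text{ contains a fork and }|D(0)|\le M\big)>0.
\]
Sum over order $n^2$ translates of this event, with disjoint boxes inside $\Lambda_n$. By part (c), for some $\delta>0$ and all large $n$,
\[
\delta n^2\le Cn\cdot\bP\big(|D(x)|\le M\text{ for some }x\in\Lambda_n\big).
\]
The last measure is at most $1+M/2$ plus the mean oscillation of $D$ on $\Lambda_n$, which is $o(n)$ by zero tilt. This is a contradiction.
\end{proof}

\subsection{Ordering and localization}

We use the decomposition of a Gibbs state into extremal components, and the fact that a product of extremal states is tail trivial~\cite[Chapter~7]{Geo11}. The components of a periodic state need not be periodic a priori.

\begin{corollary}\label{cor:order}
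Any two extremal periodic Gibbs states of the height function are comparable under $\preceq$. Every ergodic periodic Gibbs state of the height function is extremal.
\end{corollary}

\begin{proof}
Let $\nu,\tilde\nu$ be periodic Gibbs states of the height function. Their dimer marginals lie in $\cG_w$. The law of $Y$ under $\nu\otimes\tilde\nu$ is absolutely continuous with respect to the corresponding $\bP$. Thus, for almost every pair of extremal components, one sign almost surely has no infinite cluster. Suppose it is the negative sign.

Reverse the finite clusters that meet a finite set $A$. This preserves the law of the configuration. On $A$, the new first function is at least the old $\hh$. Hence the first component dominates the second. This proves the first claim.

Now let $\nu=\tilde\nu$ be ergodic, with extremal components $\nu^\alpha$. Put $u_\alpha(x)=\nu^\alpha(\arctan h(x))$. By the ergodic theorem, the averages of $u_\alpha$ over $\Lambda_n$ converge to a limit that is the same for almost every $\alpha$. For almost every pair $(\alpha,\alpha')$, the function $u_\alpha-u_{\alpha'}$ has constant sign. So the averages of $|u_\alpha-u_{\alpha'}|$ tend to zero. Taking expectations and using periodicity gives $u_\alpha=u_{\alpha'}$ almost surely. Comparable measures with the same values of $u$ are equal, so $\nu$ is extremal.
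\end{proof}

\begin{corollary}\label{cor:local}
Let $\mu,\tilde\mu\in\cG_w$. Suppose that independently sampled extremal components of $\mu$ and $\tilde\mu$ are almost surely distinct. Then $\mu$ is localized.
\end{corollary}

\begin{proof}
Sample the two coverings and the variables $\beta$, and normalize $D(0)=0$. Let $J^+$ be the set of $s\in4\Z$ for which the pair $(h,\hh+s)$ has an infinite positive cluster. Define $J^-$ in the same way with negative clusters.

The positive clusters at level $s$ are obtained by joining sites of $\{D>s\}$ that are $*$-adjacent or lie on opposite sides of a site with $\beta=1$. Hence $J^+$ is closed downwards. Likewise $J^-$ is closed upwards. By Proposition~\ref{prop:swap}, the two sets are almost surely disjoint.

Fix a pair of extremal components. The event $\{J^-=\emptyset\}$ has probability $0$ or $1$. Suppose it has probability $1$, and form the measure $\bP$ from these components. Let $A$ be an event depending on the increments of both functions in $\Lambda_r$, and let $A^*$ be the same event with the two functions exchanged. Take $t\in4\Z$ with $t>4r$. On $\{D(0)=-t\}$, the box $\Lambda_r$ lies in a finite negative cluster. Reversing this cluster preserves $\bP$, so
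\[
\bP(A,\ D(0)=-t)\le\bP(A^*,\ D(0)=t).
\]
The two sides are the probabilities of $A$ and $A^*$ under the product of the components. Exchanging $A$ and $A^*$ gives equality, so the components coincide. The same holds if $J^+$ is empty.

By assumption, then, both sets are almost surely non-empty, and $s=\max J^+$ exists. The field $D-s$ is stationary under $(m\Z)^2$, so the variables $D(x)-D(0)$ are tight. Put $H_x=h(x)-h(0)$, and let $a_x$ be a median of $\hh(x)-\hh(0)$. By independence,
\[
\mu(|H_x-a_x|>K)\le2\,(\mu\otimes\tilde\mu)(|D(x)-D(0)|>K).
\]
Hence the variables $H_x-a_x$ are tight. By periodicity, $|a_{2x}-2a_x|\le C'$ for all $x\in(m\Z)^2$, and so $|2^{-k}a_{2^kx}-a_x|\le C'$. Zero tilt gives $2^{-k}a_{2^kx}\to0$. Thus $a_x$ is bounded and $H_x$ is tight.
\end{proof}

\section{Classification of the Gibbs states}

\begin{proof}[Proof of Theorems~\ref{thm:dimers} and~\ref{thm:heights}]
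\emph{States of the height function.} Suppose that a periodic Gibbs state of the height function exists. By Corollary~\ref{cor:order}, every such state is a mixture of extremal periodic ones. Each of these has an index, by Proposition~\ref{prop:symmetry}. Symmetries act transitively on indices, so every index occurs.

Let $\nu,\tilde\nu$ have the same index $k$. By Corollary~\ref{cor:order}, we may assume $\nu\preceq\tilde\nu$. The map $\Theta_{k+3}$ fixes both and reverses the order, so $\nu=\tilde\nu$. There is therefore exactly one state $\nu_k$ of each index. These states are comparable and their centres $k+\frac32$ increase, so $\nu_k\preceq\nu_{k+1}$. By uniqueness, symmetries permute them as they permute the $c_k$.

The dimer marginal $\mu_k$ of $\nu_k$ is extremal and localized, and it depends only on $k$ modulo $4$. Under $\nu_k$, the empirical distribution of $h-h(0)$ on $\Lambda_n$ converges almost surely to a law symmetric about a point of $k+\frac32+4\Z$. This empirical distribution is a function of the covering. Hence $\mu_0,\dots,\mu_3$ are distinct.

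\medskip\noindent\emph{Localized dimer states.} Let $\mu\in\cG_w$ be localized, with period $m$. Consider the law of $h-h(z)$, where $z$ is uniform in $(m\Z)^2\cap\Lambda_n$. These laws are tight and asymptotically periodic. They obey the DLR equation in any box that does not contain $z$. A limit point is thus a periodic Gibbs state of the height function with dimer marginal $\mu$. So the states $\mu_k$ exist, and $\mu$ is a mixture of them.

\medskip\noindent\emph{General dimer states.} Let $\mu\in\cG_w$ be ergodic. If its extremal decomposition had no atom, then Corollary~\ref{cor:local} with $\tilde\mu=\mu$ would show that $\mu$ is localized. It would then be a mixture of four extremal states, which is a contradiction. So there is an atom. Its translates by the period lattice have equal mass and are therefore finite in number. By ergodicity, $\mu$ is their average, and each of them is periodic. Thus every element of $\cG_w$ is a mixture of extremal elements of $\cG_w$.

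Suppose that the height function has no periodic Gibbs state. Then no element of $\cG_w$ is localized. By Corollary~\ref{cor:local}, $\cG_w$ has at most one extremal element, and hence at most one element. Since $\cG_w$ is invariant under all lattice automorphisms, so is this element. This is case (i).

Otherwise, any extremal $\mu\in\cG_w$ differs from $\mu_0$ or from $\mu_1$. By Corollary~\ref{cor:local} it is localized, so it equals some $\mu_k$. This is case (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:decay}]
By periodicity and zero tilt, the mean of $h(x)-h(0)$ is bounded. Consider two lattice paths from $0$ to $x$ that follow the two halves of the boundary of the square with diagonal $[0,x]$. The increment $h(x)-h(0)$ is an affine function of the occupation variables along either path. Its variance is the covariance of these two expressions.

A point of one path at distance $i$ from the nearer endpoint is at distance of order $i$ from the other path. The variance is therefore at most $C\sum_{i\ge1}i^{-1-\varepsilon}$. So $\mu$ is localized, and Theorem~\ref{thm:dimers} applies.
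\end{proof}

\section{Discussion and open questions}

{\bf The transition point.} Theorem~\ref{thm:dimers} divides $[1,\infty)$ into a rough set and a columnar set. The simulations of~\cite{AJM05} place a single transition near $w=4.7$. The measures are monotone in their boundary conditions, but we know of no monotonicity in $w$.

\begin{question}
Show that there is $w_c>1$ such that (i) holds for $w\le w_c$ and (ii) holds for $w>w_c$.
\end{question}

{\bf Decay of correlations.} Our arguments give no rates.

\begin{question}
Show that the height variance grows logarithmically in case (i), and that truncated correlations decay exponentially in each of the four states in case (ii).
\end{question}

{\bf Other lattices.} Section~\ref{sec:symmetry} uses a symmetry that reverses the order of heights and acts on the plane as a translation. Lozenge tilings have no such symmetry.

\begin{question}
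Classify the periodic Gibbs states of zero tilt for dimers on the hexagonal lattice with a factor $w\ge1$ for each flippable hexagon.
\end{question}

\begin{thebibliography}{GMRT26}

\bibitem[AIJ+06]{AIJ06} F.~Alet, Y.~Ikhlef, J.~L. Jacobsen, G.~Misguich, and V.~Pasquier, \emph{Classical dimers with aligning interactions on the square lattice}, Phys. Rev. E \textbf{74} (2006), 041124.

\bibitem[AJM+05]{AJM05} F.~Alet, J.~L. Jacobsen, G.~Misguich, V.~Pasquier, F.~Mila, and M.~Troyer, \emph{Interacting classical dimers on the square lattice}, Phys. Rev. Lett. \textbf{94} (2005), 235702.

\bibitem[BK89]{BK89} R.~M. Burton and M.~Keane, \emph{Density and uniqueness in percolation}, Comm. Math. Phys. \textbf{121} (1989), 501--505.

\bibitem[CPST21]{CPST21} N.~Chandgotia, R.~Peled, S.~Sheffield, and M.~Tassy, \emph{Delocalization of uniform graph homomorphisms from $\Z^2$ to $\Z$}, Comm. Math. Phys. \textbf{387} (2021), 621--647.

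\bibitem[DRT19]{DRT19} H.~Duminil-Copin, A.~Raoufi, and V.~Tassion, \emph{Sharp phase transition for random-cluster and Potts models via decision trees}, Ann. of Math. \textbf{189} (2019), 75--99.

\bibitem[FKG71]{FKG71} C.~M. Fortuin, P.~W. Kasteleyn, and J.~Ginibre, \emph{Correlation inequalities on some partially ordered sets}, Comm. Math. Phys. \textbf{22} (1971), 89--103.

\bibitem[Geo11]{Geo11} H.-O. Georgii, \emph{Gibbs measures and phase transitions}, 2nd ed., De Gruyter, 2011.

\bibitem[GMRT26]{GMRT26} A.~Giuliani, V.~Mastropietro, B.~Renzi, and F.~Toninelli, \emph{Rough-to-frozen transition in non-integrable dimer models}, arXiv:2611.05516, 2026.

\bibitem[GMT17]{GMT17} A.~Giuliani, V.~Mastropietro, and F.~L. Toninelli, \emph{Height fluctuations in interacting dimers}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{53} (2017), 98--168.

\bibitem[GP23]{GP23} A.~Glazman and R.~Peled, \emph{On the transition between the disordered and antiferroelectric phases of the 6-vertex model}, Electron. J. Probab. \textbf{28} (2023); arXiv:1909.03436.

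\bibitem[HP77]{HP77} O.~J. Heilmann and E.~Praestgaard, \emph{Crystalline ordering in lattice models of hard rods with nearest neighbor attraction}, Chem. Phys. \textbf{24} (1977), 119--123.

\bibitem[Hol74]{Hol74} R.~Holley, \emph{Remarks on the FKG inequalities}, Comm. Math. Phys. \textbf{36} (1974), 227--231.

\bibitem[Kas61]{Kas61} P.~W. Kasteleyn, \emph{The statistics of dimers on a lattice}, Physica \textbf{27} (1961), 1209--1225.

\bibitem[KOS06]{KOS06} R.~Kenyon, A.~Okounkov, and S.~Sheffield, \emph{Dimers and amoebae}, Ann. of Math. \textbf{163} (2006), 1019--1056.

\bibitem[LT24]{LT24} P.~Lammers and M.~Tassy, \emph{Macroscopic behavior of Lipschitz random surfaces}, Probab. Math. Phys. \textbf{5} (2024).

\bibitem[PCF14]{PCF14} S.~Papanikolaou, D.~Charrier, and E.~Fradkin, \emph{Ising nematic fluid phase of hard-core dimers on the square lattice}, Phys. Rev. B \textbf{89} (2014), 035128.

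\bibitem[RK88]{RK88} D.~S. Rokhsar and S.~A. Kivelson, \emph{Superconductivity and the quantum hard-core dimer gas}, Phys. Rev. Lett. \textbf{61} (1988), 2376--2379.

\bibitem[RPM08]{RPM08} A.~Ralko, D.~Poilblanc, and R.~Moessner, \emph{Generic mixed columnar-plaquette phases in Rokhsar--Kivelson models}, Phys. Rev. Lett. \textbf{100} (2008), 037201.

\bibitem[She05]{She05} S.~Sheffield, \emph{Random surfaces}, Ast\'erisque \textbf{304} (2005).

\bibitem[Syl06]{Syl06} O.~F. Sylju{\aa}sen, \emph{The plaquette phase of the square lattice quantum dimer model}, Phys. Rev. B \textbf{73} (2006), 245105.

\bibitem[TF61]{TF61} H.~N.~V. Temperley and M.~E. Fisher, \emph{Dimer problem in statistical mechanics---an exact result}, Philos. Mag. \textbf{6} (1961), 1061--1063.

\end{thebibliography}
\end{document}
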